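# Logarithmic stability up to the light cone, with applications to data-generated internal waves and Gel'fand's inverse problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that unique continuation for the wave equation is logarithmically stable in the whole optimal domain. The best known modulus was doubly logarithmic. We give two applications. First, the internal waves obtained by block Cholesky factorization of the boundary-data Gramian converge in every dimension, with no assumption on its condition number. The rate is logarithmic, and no power rate is possible. Second, Gel'fand's inverse boundary problem is logarithmically stable for all manifolds of bounded geometry, which improves the known log-log estimate.

## 1. Results

Druskin, Moskow and Zaslavsky [12] proved that, in one dimension, Cholesky factorization of the data-driven Gramian recovers the waves inside an unknown medium. They left the multidimensional case open. We reduce it to the cost of controlling waves in the minimal time. The same quantity limits the known stability estimates for the boundary control method, so we begin with the unique continuation estimate that bounds it.

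Throughout, $n\ge2$, $\Lambda\ge1$, functions are real, and $\|\cdot\|$ is an $L^2$ norm or an operator norm.

### 1.1 Unique continuation

Call a complete connected smooth Riemannian $n$-manifold $X$ without boundary *$\Lambda$-bounded* if $\operatorname{inj}X\ge1/\Lambda$ and $|\mathrm{Rm}|+|\nabla \mathrm{Rm}|\le\Lambda$. Let $P=\partial_t^2-\Delta+q(x)$ with $\|q\|_\infty\le\Lambda$.

Fix $0<\rho\le1$ and any family of pairs $(z_i,T_i)$, where $0<T_i\le\Lambda$ and the points $z_i$ lie in a set of diameter at most $\Lambda$. Put
$$\mathcal O=\bigcup_i(-T_i,T_i)\times B(z_i,\rho),\qquad r(x)=\sup_i\,[T_i-(d(x,z_i)-\rho)_+],$$
$$\mathcal D_h=\{(t,x):|t|<r(x)-h\},\qquad \mathcal D=\mathcal D_0 .$$
By Tataru's theorem [22], a solution of $Pu=0$ that vanishes in $\mathcal O$ vanishes in $\mathcal D$.

**Theorem A.** *There are an absolute constant $N_1$ and $C=C(n,\Lambda,\rho)$ with the following property. Let $u\in H^1(\mathcal D)$ and $\mathcal E=\|u\|_{L^2(\mathcal O)}+\|Pu\|_{L^2(\mathcal D)}<\infty$. For all $0<h<1$ and $\mu>0$,*
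$$\|u\|_{L^2(\mathcal D_h)}\le \frac{Ch^{-N_1}}{\mu}\|u\|_{H^1(\mathcal D)}+e^{C\mu}\mathcal E. \tag{1}$$
*If all $T_i\ge\rho$, then, with $\alpha=1/(2N_1+1)$,*
$$\|u\|_{L^2(\mathcal D)}\le \frac{C\|u\|_{H^1(\mathcal D)}}{\big(\log(1+\|u\|_{H^1(\mathcal D)}/\mathcal E)\big)^{\alpha}}. \tag{2}$$

**Previous results.** At a fixed distance $h$ from the cone, logarithmic estimates are due to Bosi–Kurylev–Lassas [8] and Laurent–Léautaud [17]. The logarithm cannot be avoided [16, 18]. The known constants grow like the exponential of a power of $1/h$ [9, 10, 14], which gives only log-log stability in $\mathcal D$. Filippas and Oksanen [14] obtained $(\log\log)^{-4/15}$ for a Euclidean ball and asked whether the double logarithm is optimal. Theorem A shows that it is not.

### 1.2 Data-generated internal waves

Let $M$ be a smooth compact connected Riemannian manifold with boundary $\Gamma$. Let $A=-\Delta+q$ with Neumann conditions and $q\in L^\infty$. Fix $T$ smaller than the width of the normal collar of $\Gamma$; in a slab, this width is half the thickness.

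In the collar, $x$ is the depth, $y\in\Gamma$, and the volume element is $J\,dx\,dy$. There we identify a function $u$ with $J^{1/2}u\in L^2(dx\,dy)$.

Put $t_k=k\tau$ and $\bar k=\lfloor T/\tau\rfloor$. Using the step pulse of [12], define the snapshots
$$u_k\psi=\cos(t_k\sqrt A)\,g_\psi,\qquad g_\psi=\tfrac2\tau\,1_{\{x<\tau/2\}}\,\psi(y),\qquad \psi\in L^2(\Gamma).$$
The sensors span a finite-dimensional space $E\subset L^2(\Gamma)$, with orthogonal projection $\Pi$. We assume only that, for a fixed $m\ge2$,
$$\|\psi-\Pi\psi\|\le C_0\tau\|\psi\|_{H^m(\Gamma)}. \tag{3}$$
Piecewise constants on a regular mesh of size $O(\tau)$, or on any finer mesh, qualify.

Let $U=(u_0,\dots,u_{\bar k}):E^{\bar k+1}\to L^2(M)$. The data are the forms $F_k(\psi,\psi')=\langle g_\psi,u_k\psi'\rangle$ on $E$, for $k\le2\bar k$. They determine the Gramian $G=U^*U$ through
$$G_{kl}=\tfrac12(F_{k+l}+F_{|k-l|}).$$
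We will see that $G$ is invertible.

Let $G'$ be any symmetric operator with $G\le G'\le G+\tau I$. This allows $G'=G$. It also allows $G'=\tilde G+\frac\tau2I$ for a symmetric noisy Gramian with $\|\tilde G-G\|\le\tau/2$. Factor $G'=LL^*$, where $L$ is block lower triangular with symmetric positive definite diagonal blocks.

Define $U^0$ and $L_0$ in the same way for a known background medium with the same boundary and a collar wider than $T$. The *data-generated internal waves* [6, 12] are
$$(\mathbf u_0,\dots,\mathbf u_{\bar k})=U^0(L_0^*)^{-1}L^* .$$

**Theorem B.** *There is $\alpha=\alpha(m)>0$ such that the following holds for small $\tau$, with $\varepsilon=|\log\tau|^{-\alpha}$.*

*(a) For all $\psi\in H^m(\Gamma)$,*
$$\max_{k\le\bar k}\|\mathbf u_k\Pi\psi-u_k\Pi\psi\|\le C\varepsilon\|\psi\|_{H^m}.$$
*Here $C$ depends only on the two metrics, $T$, $m$, $C_0$ and the $L^\infty$ norms of the potentials.*

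*(b) Suppose the metrics agree, $q^0=0$, and $q\in C^2$ vanishes near $\Gamma$. For $\varepsilon\le t_k\le T$,*
$$\Big\|\int_0^{t_k}q\,dx+\frac2\varepsilon\int_{t_k-\varepsilon}^{t_k}(\mathbf u_k-u_k^0)\Pi1\,dx\Big\|_{L^2(\Gamma)}\le C_q\sqrt\varepsilon .$$

*(c) Let $M$ be a flat slab with cross-section $(\mathbb R/2\pi\mathbb Z)^{n-1}$, let $q^0=0$, and fix an integer $j\ge3$. For each small $\tau$ there is $q\ge0$ with $\|q\|_{C^j}\le2$ such that $u_{\bar k}1$ has distance at least $c|\log\tau|^{-2j-4}$ from the span of the background snapshots, whatever the sensors.*

The error in (a) is absolute, as in [12]. The snapshots have size $\tau^{-1/2}$, so (a) recovers their $O(1)$ scattered part. If the two metrics differ, (a) says that the algorithm computes the true wave in travel-time coordinates. Part (b) is a convergent direct inversion formula with no smallness assumption. Part (c) shows that no power rate, such as the one-dimensional $\sqrt\tau$, can hold in (a).

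**Previous results.** The bounds in [12] contain the condition number of $G$ and give convergence in one dimension. The sequel [13] has two-dimensional experiments and lists multidimensional convergence as future work. Layered media and waveguides are analysed in [7]. For complete continuous data, triangular factorization is known to recover the waves, by Belishev's amplitude formula [2, 5]; see [3] for its stability. That formula is the model for our proof, but it does not cover finitely many sensors and samples or give a rate.

### 1.3 Gel'fand's problem

Let $\mathcal M(n,\Lambda)$ consist of the compact connected smooth domains $M$ in $\Lambda$-bounded manifolds such that:

- the intrinsic diameter of $M$ and the second fundamental form of $\Gamma=\partial M$ are bounded by $\Lambda$;
- $\operatorname{inj}\Gamma\ge1/\Lambda$, and $\Gamma$ has a two-sided normal collar of width $1/\Lambda$.

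By attaching a cylindrical end, one sees that each bounded-geometry class of [10] lies in some $\mathcal M(n,\Lambda)$.

Let $\lambda_j,\varphi_j$ be the Neumann eigenvalues and orthonormal eigenfunctions of $-\Delta$. Define an operator on $L^2(\Gamma)$ by
$$\mathcal F(t)=\sum_j\frac{1-\cos(t\sqrt{\lambda_j})}{\lambda_j}\,\varphi_j|_\Gamma\otimes\varphi_j|_\Gamma .$$
It gives the boundary response at time $t$ to a constant Neumann source switched on at time $0$.

**Theorem C.** *Let $M_1,M_2\in\mathcal M(n,\Lambda)$ have isometrically identified boundaries, let $R=\max_i\max_{M_i}d(\cdot,\Gamma)$, and let $0<\delta<1/2$. Assume one of the following:*

*(i) $\|\mathcal F_1(t)-\mathcal F_2(t)\|\le\delta$ for $0\le t\le2R+1/\Lambda$.*

*(ii) For some choice of eigenfunctions, $\big|\sqrt{\lambda^1_j}-\sqrt{\lambda_j^2}\big|\le\delta$ and $\|\varphi_j^1-\varphi_j^2\|_{L^2(\Gamma)}\le\delta$ for all $j\le1/\delta$.*

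*Then the Gromov–Hausdorff distance satisfies*
$$d_{GH}(M_1,M_2)\le C(n,\Lambda)\,|\log\delta|^{-\alpha_0/n},$$
*where $\alpha_0>0$ is an absolute constant.*

**Previous results.** Uniqueness is due to Belishev–Kurylev [4], and stability without a rate to Anderson et al. [1]. Hölder estimates are known under geometric conditions such as generic simplicity [21]. The best general bound was $(\log|\log\delta|)^{-c}$, due to Burago, Ivanov, Lassas and Lu [10], following [9] for closed manifolds. Both papers leave open whether the double logarithm is optimal.

**Scope.** We do not optimize the exponents, and we prove no lower bound for Theorem C. Theorem B uses sensors on the whole boundary and the symmetric square root in the block factorization. It does not cover the triangular square root used in the experiments of [13].

## 2. Proof of Theorem A

Gaussian smoothing in time goes back to Robbiano [20] and Tataru [22], and hyperboloidal weights appear in [10, 14]. Earlier proofs iterate a local estimate, and the iteration causes the exponential loss.

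We instead keep the smoothing parameter $s$ as a variable and use one weight in $(s,t,x)$. The heat equation bounds the local time frequency in terms of the weight. In that frequency range the weight is pseudoconvex for $P$. As $s$ grows, the region where the weight is positive moves out to the cone.

By monotone convergence, we may assume in proving (1) that the family is finite. Constants $C,c$ depend on $n,\Lambda,\rho$. The symbol $C_h$ denotes quantities $Ch^{-j}$ with $j$ absolute. It suffices to prove (1) with $\mathcal D_{4h}$ on the left, for small $h$ and $\mu\ge C_h$, since (1) is trivial for smaller $\mu$.

### 2.1 Support functions

Put
$$\hat r(x)=\max_i\,[T_i-h-(d(x,z_i)-\rho+h)_+],$$
so that $r-2h\le\hat r\le r-h$. Call $x$ *observed* if some maximizing index has $d(x,z_i)<\rho$. In that case $(t,x)\in\mathcal O$ whenever $|t|<\hat r(x)$.

Let $K=\sqrt\Lambda\coth(\sqrt\Lambda\rho)$. If $x_0$ is not observed, there are normal coordinates $x=(x_1,x')$ at $x_0$ in which
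$$\hat r(x)\ge r_*(x)-C|x|^3\quad(|x|\le h),\qquad r_*(x)=\hat r(x_0)+x_1-\tfrac K2|x'|^2. \tag{4}$$
This is Calabi's device [11]. For a maximizing index $i$, let $p=\exp_{x_0}(\rho e_1)$ lie on a minimizing geodesic to $z_i$. Then $d(x,z_i)\le d(x,p)+d(x_0,z_i)-\rho$. Toponogov's hinge theorem bounds $d(x,p)$ by the corresponding distance in curvature $-\Lambda$, which is $\rho-x_1+\frac K2|x'|^2+O(|x|^3)$. This proves (4).

### 2.2 The weight

Let $N$ be a large absolute constant. For $s,a,b>0$ define
$$p_1=K+\frac1a,\qquad p_2=K+\frac1b,\qquad \ell=\frac1{p_1+p_2},\qquad \kappa=\frac{\ell^2}{128N^2s},$$
$$\theta=s^{1/4}\big(ab\,e^{K(a+b)}\big)^N,\qquad \Phi=\kappa(\theta-1).$$
For $0<s\le s_1:=16h^{-8N}$, substitute $a=\hat r(x)+t$ and $b=\hat r(x)-t$, and put
$$\phi(s,t,x)=\kappa\min\{(\theta-1)_+,1\}.$$
Set $\phi=\theta=0$ where $|t|\ge\hat r(x)$. Let $\mathcal R=\{1<\theta<3/2\}$.

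Where $\theta\ge1/2$ we have $s\ge c$ and $a,b\ge ch^2$. Hence $\phi$ vanishes for small $s$ and is $C_h$-Lipschitz. The derivatives of $\Phi$ up to order three are bounded by $C_h$ where $1/2\le\theta\le2$. Since $\ell\le\min(a,b)$, and $\theta(s_1)\ge2$ when $a,b\ge h$,
$$0\le\phi\le C,\qquad \phi\le\frac{(\hat r-|t|)_+^2}{8s},\qquad \phi(s_1,\cdot)\ge\frac{ch^2}{s_1}\ \text{ on }\mathcal D_{3h}. \tag{5}$$

We have $\theta_a=Np_1\theta$ and $\kappa_a=2\kappa\ell/a^2\in[0,2\kappa p_1]$, and likewise in $b$. Thus $|\phi_t|\le4N\kappa/\ell$, that is, $\phi_t^2\le\kappa/(8s)$. Also $\phi_s=(1-\frac34\theta)\kappa/s$ for $1<\theta<2$, and $\phi_s=-\kappa/s$ for $\theta>2$. On $\mathcal R$ we have $\Phi_a+\Phi_b\ge N\kappa/\ell=(\kappa/128s)^{1/2}$. Therefore
$$\phi_s+\phi_t^2\le0\ \text{ a.e. outside }\mathcal R,\qquad \phi_s+\phi_t^2\le48(\Phi_a+\Phi_b)^2\ \text{ on }\mathcal R. \tag{6}$$

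Next, $|\kappa_{aa}|\le10\kappa p_1^2$ and $|\kappa_{ab}|\le6\kappa p_1p_2$. So on $\mathcal R$, up to factors $1+O(1/N)$ with absolute constants,
$$\Phi_a=\kappa\theta Np_1,\qquad \Phi_{aa}=\kappa\theta N^2p_1^2,\qquad \Phi_{ab}=\kappa\theta N^2p_1p_2,$$
and symmetrically in $b$. Define
$$\mathcal B(\nu)=(1+\nu^2)\big[\Phi_{aa}\Phi_b^2+\Phi_{bb}\Phi_a^2-K(\Phi_a+\Phi_b)\Phi_a\Phi_b\big]+2(1-\nu^2)\Phi_{ab}\Phi_a\Phi_b .$$
Let $Q=(\kappa\theta)^3N^4p_1^2p_2^2$. Each of the three products containing a second derivative equals $Q(1+O(1/N))$. The product containing $K$ is $O(Q/N)$, because $K(p_1+p_2)\le2p_1p_2$. We can therefore fix $N$ so that
$$\mathcal B(\nu)=Q\,(4+O(1/N))\ge Q\ge1/C_h\qquad\text{on }\mathcal R,\ \text{ for }\nu^2\le49. \tag{7}$$

### 2.3 A local estimate

Let $\zeta_0=(s_0,t_0,x_0)\in\mathcal R$ with $x_0$ not observed, and use the coordinates of (4). Let $\varphi$ be the second-order Taylor polynomial at $\zeta_0$ of
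$$\Phi(s,r_*+t,r_*-t)-\mu^{-1/10}|\zeta-\zeta_0|^2,\qquad \zeta=(s,t,x).$$
Put $\varrho=\mu^{-2/5}$. Near $\zeta_0$ we have $\phi\ge\Phi$ and $\Phi_a+\Phi_b>0$. Since $C_h\mu\varrho^3\le1$, (4) gives
$$\mu\varphi\le\mu\phi+1-\mu^{9/10}|\zeta-\zeta_0|^2\quad\text{for }|\zeta-\zeta_0|\le\varrho, \tag{8}$$
while $\mu\varphi\ge\mu\phi-1$ for $|\zeta-\zeta_0|\le\mu^{-2}$.

Below, $\partial$ denotes derivatives in $(t,x)$ only, and all integrals are over $s\le s_1$.

**Lemma 1.** *If $V$ vanishes for $|\zeta-\zeta_0|\ge\varrho$ and $V,V_s,\partial^2V\in L^2$, then*
$$\|e^{\mu\varphi}V\|\le\|e^{\mu\varphi}PV\|+\|e^{\mu\varphi}(\mu\partial_s-\partial_t^2)V\|.$$

*Proof.* Suppose not. Put $w=e^{\mu\varphi}V$ and normalize $\|w\|=1$, so that both terms on the right are less than $1$. In normal coordinates, $\Delta$ differs from the flat Laplacian by $O(\varrho^2)\partial^2+O(1)\partial$.

*Size of the derivatives.* Conjugate the parabolic operator $2(\mu\partial_s-\partial_t^2)+P$. Integration by parts gives $\|\partial^2w\|\le\|2\mu w_s-\Delta_{t,x}w\|$ for the flat Laplacian $\Delta_{t,x}$, since the boundary term at $s_1$ has the favourable sign. Hence
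$$\|\partial^2w\|\le C\varrho^2\|\partial^2w\|+C_h\mu\|\partial w\|+C_h\mu^2.$$
As $\|\partial w\|^2\le\|\partial^2w\|$, we get $\|\partial w\|\le C_h\mu$ and $\|\partial^2w\|\le C_h\mu^2$.

From now on $\approx$ means equality up to $C_h\mu^{-1/10}$, and derivatives of $\Phi$ are evaluated at $\zeta_0$.

*The heat equation.* Pairing $e^{\mu\varphi}(\mu\partial_s-\partial_t^2)V$ with $w$ gives
$$\|w_t\|^2\le1+\mu^2\int(\varphi_s+\varphi_t^2)w^2 .$$
By (6), the number $\nu=\|w_t\|/\big(\mu(\Phi_a+\Phi_b)\big)$ satisfies $\nu^2\le49$.

*The wave equation.* Use the linear coordinates $a=x_1+t$, $b=x_1-t$, $x'$. The flat wave operator is $\Box=4\partial_a\partial_b+\Delta_{x'}$, and we raise indices with its metric. Then $e^{\mu\varphi}\Box e^{-\mu\varphi}=\mathsf S-\mathsf A$, with symmetric and antisymmetric parts
$$\mathsf S=\Box+\mu^2\varphi^i\varphi_i,\qquad \mathsf A=\mu(2\varphi^i\partial_i+\Box\varphi).$$
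Also $\|(\mathsf S-\mathsf A)w\|\le C_h(\varrho^2\mu^2+\mu)\le C_h\mu^{6/5}$. Since $\varphi$ is quadratic, computing $[\mathsf S,\mathsf A]$ gives
$$\|\mathsf Sw\|^2+\|\mathsf Aw\|^2+4\mu^3\mathcal I=\|(\mathsf S-\mathsf A)w\|^2\le C_h\mu^{12/5}, \tag{9}$$
where
$$\mathcal I=\int\varphi^{ij}\big(\mu^{-2}w_iw_j+\varphi_i\varphi_jw^2\big).$$
Because $|\mathcal I|\le C_h$, it follows that $\|\mathsf Sw\|+\|\mathsf Aw\|\le C_h\mu^{3/2}$.

On the support of $w$, the gradient and Hessian of $\varphi$ in $(t,x)$ are
$$\approx\Phi_a\,da+\Phi_b\,db,\qquad \approx\Phi_{aa}\,da^2+2\Phi_{ab}\,da\,db+\Phi_{bb}\,db^2-K(\Phi_a+\Phi_b)|dx'|^2 .$$
The bound on $\mathsf Aw$ gives $\mu^{-1}(\Phi_bw_a+\Phi_aw_b)\approx0$ in $L^2$. Since $w_t=w_a-w_b$,
$$\frac{w_a}\mu\approx\frac{\Phi_a\,w_t}{\mu(\Phi_a+\Phi_b)},\qquad \frac{w_b}\mu\approx-\frac{\Phi_b\,w_t}{\mu(\Phi_a+\Phi_b)} .$$
Then $\mu^{-2}\langle\mathsf Sw,w\rangle\approx0$ gives
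$$\mu^{-2}\|\nabla_{x'}w\|^2\approx4(1+\nu^2)\Phi_a\Phi_b.$$
Finally, up to errors $C_h\mu^{-1/10}$ in the coefficients,
$$\varphi^{ij}\xi_i\xi_j=4\Phi_{aa}\xi_b^2+8\Phi_{ab}\xi_a\xi_b+4\Phi_{bb}\xi_a^2-K(\Phi_a+\Phi_b)|\xi'|^2 .$$
Substituting, we find $\mathcal I\approx4\mathcal B(\nu)\ge1/C_h$, by (7). But (9) gives $\mathcal I\le C_h\mu^{-3/5}$. This is a contradiction for $\mu\ge C_h$. ∎

### 2.4 The global estimate

Using a partition of unity at scale $ch$, choose $\chi\in C_c^\infty(\mathcal D)$ with $0\le\chi\le1$, $\chi=1$ on $\mathcal D_h$, and $|\nabla^j\chi|\le Ch^{-j}$ for $j\le2$. Put
$$v=\chi u,\qquad \tilde v(s)=e^{(s/\mu)\partial_t^2}v,\qquad w=e^{\mu\phi}\tilde v,\qquad \mathcal N=\|u\|_{H^1(\mathcal D)}+e^{C\mu}\mathcal E .$$
For fixed $(s,x)$, (5) shows that $e^{\mu\phi}e^{(s/\mu)\partial_t^2}$ has norm at most $e^{C\mu}$ on $L^2(\mathbb R_t)$. On functions supported in $|t|\ge\hat r(x)$ its norm is at most $\sqrt2$, because $e^{\mu\phi}$ absorbs at most half of the Gaussian exponent.

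The commutator $[P,\chi]u$ has such support. At an observed $x$, the part of $v$ without such support lies in $\mathcal O$. Hence
$$\|e^{\mu\phi}P\tilde v\|+\|w\,1_{\{x\text{ observed}\}}\|\le\mu^C\mathcal N. \tag{10}$$

Let $Y=\int_{\mathcal R}w^2$. The heat equation for $\tilde v$ gives, for a.e. $s$,
$$\frac\mu2\frac d{ds}\|w(s)\|^2+\|w_t(s)\|^2=\mu^2\int(\phi_s+\phi_t^2)\,w(s)^2 .$$
By (6), only $\mathcal R$ contributes positively on the right. Pairing $P\tilde v$ with $e^{2\mu\phi}\tilde v$ gives
$$\|\nabla_xw\|^2\le\|w_t\|^2+C_h\mu^2\|w\|^2+\|e^{\mu\phi}P\tilde v\|^2.$$
Together these yield
$$\sup_{s\le s_1}\|w(s)\|^2+\|w\|^2+\|e^{\mu\phi}\partial\tilde v\|^2\le\mu^C(\mathcal N^2+Y). \tag{11}$$

Cover the unobserved part of $\mathcal R$ by at most $\mu^C$ balls of radius $\mu^{-2}$ centred in that part. At each centre $\zeta_0$, apply Lemma 1 to $\tilde v$ times a cutoff equal to $1$ for $|\zeta-\zeta_0|\le\varrho/2$. By (8), the commutator terms gain a factor $e^{-\mu^{1/10}/4}$. Summing, and using (10) and (11),
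$$Y\le\mu^C\mathcal N^2+\mu^Ce^{-\mu^{1/10}/2}(\mathcal N^2+Y).$$
For $\mu\ge C$ we absorb the last term, so $Y\le\mu^C\mathcal N^2$. Put $\sigma=s_1/\mu$. Now (11) and (5) give
$$\|e^{\sigma\partial_t^2}v\|_{L^2(\mathcal D_{3h})}\le\mu^Ce^{-ch^2/\sigma}\mathcal N. \tag{12}$$

### 2.5 Removing the smoothing

For complex $z$ with $|z-2\sigma|\le\sigma/2$, the kernel of $e^{(z-\sigma)\partial_t^2}$ is bounded by $C\sigma^{-1/2}e^{-ct^2/\sigma}$. Thus (12), with a smaller $c$, holds for $e^{z\partial_t^2}v$ on $\mathcal D_{4h}$.

Let $j=\lceil ch^2/4\sigma\rceil$. Let $v_j$ be the Taylor polynomial of degree $j-1$ of $z\mapsto e^{z\partial_t^2}v$ at $z=2\sigma$, evaluated at $z=0$. Cauchy's estimates give, for $\mu\ge C_h$,
$$\|v_j\|_{L^2(\mathcal D_{4h})}\le4^j\mu^Ce^{-ch^2/\sigma}\mathcal N\le\mathcal N/\mu.$$
At time frequency $\omega$, the map $v\mapsto v-v_j$ has multiplier $e^{-y}\sum_{i\ge j}y^i/i!$, where $y=2\sigma\omega^2$. This is at most $\min(1,y/j)\le\sqrt{y/j}$. Therefore
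$$\|v-v_j\|\le\frac{C\sigma}h\|v_t\|\le\frac{C_h}\mu\|u\|_{H^1(\mathcal D)} .$$
This proves (1).

### 2.6 The edge of the domain

The family may again be infinite.

**Lemma 2.** *Suppose all $T_i\ge\rho$. For $0\le\gamma\le\rho/4$, $0<h\le\rho/4$ and $v\in H^1(\{r>\gamma\})$,*
$$\int_{\{\gamma<r\le\gamma+h\}}v^2\le Ch\|v\|^2_{H^1(\{r>\gamma\})}.$$

*Proof.* On $\{r<\rho\}$ we have $d(\cdot,z_i)>\rho$ for all $i$, and $r=\sup_i(T_i+\rho-d(\cdot,z_i))$. So $|\nabla r|=1$ a.e. there. Also $\Delta r\ge-C$ in distributions, since Laplacian comparison gives this for each member of the family and suprema preserve it.

Let $\eta$ be piecewise linear, equal to $1$ on $[\gamma+h,\rho/2]$ and zero outside $(\gamma,3\rho/4)$. Testing against $\eta(r)v^2$ gives $\int\eta'(r)v^2\le C\|v\|_{H^1}^2$, which implies the claim. ∎

Apply Lemma 2 with $\gamma=|t|$ when $|t|\le\rho/4$. Where $r(x)>\rho/4$, use the one-dimensional Sobolev inequality in $t$. This gives
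$$\|u\|_{L^2(\mathcal D\setminus\mathcal D_h)}\le C\sqrt h\,\|u\|_{H^1(\mathcal D)}.$$
Let $\mathcal L$ be the logarithm in (2); we may assume it is large. Taking $\mu=\mathcal L/2C$ and $h=\mathcal L^{-2\alpha}$ in (1) proves (2). ∎

## 3. The cost of boundary control in minimal time

Let $M\subset X$ belong to $\mathcal M(n,\Lambda)$, and let $\|q\|_\infty\le\Lambda$. For $|s|\le2$, $H^s$ denotes the Sobolev scale of the Neumann Laplacian on $M$.

On bounded time intervals, $\cos(t\sqrt A)$ is bounded on this scale and $S(t)=\sin(t\sqrt A)/\sqrt A$ gains one derivative. The trace theorem gives $\|\psi\delta_\Gamma\|_{H^{-3/4}}\le C\|\psi\|$. For $f\in C^1([0,\infty);L^2(\Gamma))$ with support in a fixed bounded interval, put
$$Wf=\int_0^\infty\cos(t\sqrt A)\,f(t)\delta_\Gamma\,dt=-\int_0^\infty S(t)\,f'(t)\delta_\Gamma\,dt.$$
Thus $\|Wf\|_{H^{1/4}}\le C\|f\|_{C^1L^2}$.

**Proposition 3.** *Take a family as in Theorem A whose balls are disjoint from $M$. Let $0<h\le1/8$, and let $\phi\in H^1(X)$ vanish outside $\{r\ge h\}$. There is a control $f$ supported in $\{0\le t\le r(y)-h/4\}$ such that*
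$$\|Wf-\phi\|_{L^2(M)}\le Ch^2\|\phi\|_{H^1},\qquad \|f\|_{C^1H^{1/2}(\Gamma)}\le e^{Ch^{-N_2}}\|\phi\|_{H^1},$$
*where $N_2=N_1+5$ and $C=C(n,\Lambda,\rho)$.*

*Proof.* Extend $q$ by zero, and write $A_X,S_X$ for the operators on $X$. Replace each $T_i$ by $T_i-h/2$, discarding nonpositive times, and call the resulting sets $\mathcal O'$ and $\mathcal D'$.

For $v\in L^2(X)$ let $u=S_X(t)v$. Then $\|u\|_{H^1(\mathcal D')}\le C\|v\|$. Since $u(0)=0$, also $\|u\|_{L^2(\mathcal O')}\le C\|u_t\|_{L^2(\mathcal O')}$.

The function $\beta(t)=\langle u(t),\phi\rangle$ satisfies $\beta(0)=0$, $\beta'(0)=\langle v,\phi\rangle$ and $|\beta''|\le C\|v\|\|\phi\|_{H^1}$. Hence
$$|\langle v,\phi\rangle|\le Ch^{-3}\|\beta\|_{L^2(0,h^2)}+Ch^2\|v\|\|\phi\|_{H^1}.$$
Now $(0,h^2)\times\{r\ge h\}\subset\mathcal D'_{h/4}$. So (1) with $\mu=h^{-N_2}$ gives
$$|\langle v,\phi\rangle|\le\Big(Ch^2\|v\|+e^{Ch^{-N_2}}\|\cos(t\sqrt{A_X})v\|_{L^2(\mathcal O')}\Big)\|\phi\|_{H^1}.$$
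By Hahn–Banach there is $F\in L^2(\mathcal O')$, even in $t$, with $\|F\|\le e^{Ch^{-N_2}}\|\phi\|_{H^1}$ and
$$\Big\|\int_0^\infty\cos(t\sqrt{A_X})F(t)\,dt-\phi\Big\|\le Ch^2\|\phi\|_{H^1}. \tag{13}$$

Convolve $F$ in time with an even mollifier $\eta$ supported in $(-h^2,h^2)$. This applies the operator $\int\eta(t)\cos(t\sqrt{A_X})\,dt$ to the integral in (13). That operator is bounded and moves $\phi$ by at most $Ch^2\|\phi\|_{H^1}$, so (13) persists.

Put $z(t)=\int_t^\infty S_X(t'-t)F(t')\,dt'$ for $t\ge0$. Since $A_Xz=F-z_{tt}$, elliptic regularity bounds $z$ in $C^1H^2(X)$ by $e^{Ch^{-N_2}}\|\phi\|_{H^1}$. By finite propagation speed, $z$ is supported in $\{t\le r-h/4\}$.

Let $f$ be the outward normal derivative of $z$ on $\Gamma$. In $M$ we have $z_{tt}+Az=f\delta_\Gamma$. Hence $Wf=-z_t(0)|_M$, which is the restriction to $M$ of the integral in (13). ∎

## 4. Proof of Theorem B

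Let $I_0=[0,\tau/2]$ and $I_k=[t_k-\tau/2,t_k+\tau/2]$ for $k\ge1$. The maps
$$e_k\psi=|I_k|^{-1/2}1_{I_k}(x)\psi(y)$$
are isometries with orthogonal ranges. By finite propagation speed, $u_k\psi$ is supported in $I_0\cup\dots\cup I_k$. Interpolation between $L^2$ and $H^1$ gives, for any interval $I\subset[0,T+\tau]$,
$$\|\phi\|_{L^2(\{x\in I\})}\le C|I|^{1/8}\|\phi\|_{H^{1/4}}. \tag{14}$$

### 4.1 The leading wave front

**Lemma 4.** *The Gramian $G$ is invertible. For $\psi\in H^2(\Gamma)$,*
$$u_k\psi=|I_k|^{-1/2}e_k\psi+w_k,\qquad \|w_k\|_{H^{1/4}}\le C\|\psi\|_{H^2}, \tag{15}$$
$$\big\||I_k|^{1/2}u_k^*e_k\psi-\psi\big\|\le C\tau^{5/8}\|\psi\|_{H^2}. \tag{16}$$

*Proof.* In the collar, $A=-\partial_x^2+B(x)$, where $B(x):H^2(\Gamma)\to L^2(\Gamma)$ is uniformly bounded. The Neumann condition becomes a Robin condition. Fix $T_1>T$ and a cutoff $\chi(x)$, supported in the collar and equal to $1$ on $[0,T_1]$.

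Let $b$ be even and supported in $(-T_1,T_1)$, and put $b_t(x)=\frac12(b(x-t)+b(x+t))$. For smooth $b$, the distribution $(\partial_t^2+A)(\chi b_t\psi)$ is the sum of:

- the term $\chi b_tB\psi$;
- a bounded multiple of $b(t)\psi\delta_\Gamma$;
- a term supported in $\{x\ge T_1\}\cap\operatorname{supp}b_t$.

By the trace theorem on the level sets of $x$, the first two have $L^1_tH^{-3/4}$ norm at most $C\|b\|_{L^1}\|\psi\|_{H^2}$. Duhamel's formula gives, for $0\le t\le T$,
$$\cos(t\sqrt A)(b\psi)=\chi b_t\psi+w+w',\qquad \|w\|_{H^{1/4}}\le C\|b\|_{L^1}\|\psi\|_{H^2}. \tag{17}$$
Here $w'$ vanishes for $x<T_1-t$, and vanishes identically if the third term is absent. By approximation, (17) holds for $b\in L^2$.

The choice $b=\frac2\tau1_{[-\tau/2,\tau/2]}$ gives (15).

Estimate (16) is trivial for $k=0$. For $k\ge1$ take $b=\tau^{-1/2}1_{I_k\cup(-I_k)}$. Then $b_{t_k}=\tau^{-1/2}$ on $I_0$, so
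$$\sqrt\tau\,u_k^*e_k\psi=\psi+\frac2{\sqrt\tau}\int_{I_0}w\,dx .$$
Since $\|b\|_{L^1}=2\sqrt\tau$, (14) gives (16).

For invertibility, suppose $\sum_{l\le k}u_l\psi_l=0$ with $k\ge1$. Pair this with $b\psi$, where $b$ is the indicator of $\{t_k+\frac\tau2-\eta<|x|<t_k+\frac\tau2\}$. Finite speed and (17) give
$$0=\frac\eta\tau\langle\psi_k,\psi\rangle+O(\eta^{3/2})\qquad(\eta\to0).$$
Hence $\psi_k=0$. Since $u_0$ is injective, all $\psi_l$ vanish. ∎

### 4.2 Earlier snapshots cancel the scattered wave

Define
$$\hat U=(U,(G'-G)^{1/2}):E^{\bar k+1}\to L^2(M)\oplus E^{\bar k+1},$$
with block columns $\hat u_k$. We regard $L^2(M)$ as the first summand. Then $\hat U^*\hat U=G'$ and $\|\hat u_k\|\le C\tau^{-1/2}$. By (3),
$$\|\hat u_k\Pi\psi-u_k\psi\|\le C\sqrt\tau\,\|\psi\|_{H^m}. \tag{18}$$
Let $P_k$ be the orthogonal projection onto $\sum_{l<k}\hat u_lE$. Put $\varepsilon_0=|\log\tau|^{-1/(8N_2)}$.

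**Lemma 5.** *If $\phi\in H^{1/4}$ is supported in $\{x\le t_k+\tau/2\}$, then*
$$\|(I-P_k)\phi\|\le C\varepsilon_0\|\phi\|_{H^{1/4}}.$$

*Proof.* Normalize $\|\phi\|_{H^{1/4}}=1$ and let $\tau\le h\le1/8$. Smooth $\phi$ at scale $h$ and cut it off to $\{h\le x\le t_k-2h\}$. By (14), this gives $\phi'$ with $\|\phi-\phi'\|\le Ch^{1/8}$ and $\|\phi'\|_{H^1}\le C/h$. If $t_k\le5h$, take $\phi'=0$.

Apply Proposition 3 to the exterior balls of a small fixed radius tangent to $\Gamma$, with all $T_i=t_k-h$. For this family $r=t_k-h-x$ in the collar. Then truncate the control in tangential frequency at the level $e^{Ch^{-N_2}}$, with $C$ large. We obtain $f$, supported in $t\le t_k-h$, with
$$\|Wf-\phi\|\le Ch^{1/8},\qquad \mathcal C:=\|f\|_{C^1H^m}\le e^{Ch^{-N_2}} .$$

Let $Z=\sum_{l<k}|I_l|\,u_lf(t_l)$. By (15), $Z$ differs from $\sum_l1_{I_l}f(t_l)$ by $O(\mathcal C)$ in $H^{1/4}$. Summation by parts and the bound $\|1_{\{x<a\}}\psi\|_{H^{1/4}}\le C\|\psi\|_{H^1}$ then give
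$$\|Z-Wf\|_{H^{1/4}}\le C\mathcal C.$$
On the other hand, $\|g_\psi-\psi\delta_\Gamma\|_{H^{-1}}\le C\sqrt\tau\|\psi\|$, and $t\mapsto\cos(t\sqrt A)f(t)\delta_\Gamma$ is $C\mathcal C$-Lipschitz into $H^{-2}$. Hence $\|Z-Wf\|_{H^{-2}}\le C\sqrt\tau\,\mathcal C$. By interpolation,
$$\|Z-Wf\|\le C\tau^{1/18}\mathcal C.$$

By (18), $Z$ lies within $C\sqrt\tau\,\mathcal C$ of the range of $P_k$. Thus
$$\|(I-P_k)\phi\|\le Ch^{1/8}+C\tau^{1/18}e^{Ch^{-N_2}} .$$
Choose $h=(C'/|\log\tau|)^{1/N_2}$ with $C'$ large. ∎

### 4.3 Proof of (a)

The operator $V=\hat U(L^*)^{-1}$ is an isometry. Its block columns satisfy $v_kL_{kk}=(I-P_k)\hat u_k$ and $\hat u_k^*v_k=L_{kk}$.

Let $\|\psi\|_{H^m}=1$ and $D=|I_k|^{1/2}L_{kk}$. Since $P_ke_k=0$, (15), (18) and Lemma 5 give
$$v_kD\,\Pi\psi=e_k\psi+O(\sqrt\tau\,\varepsilon_0).$$
Apply the bounded operator $|I_k|^{1/2}\hat u_k^*$ and use (16). This gives
$$(D^2-I)\Pi\psi=O(\sqrt\tau\,\varepsilon_0).$$
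Because $D$ is positive, $\|(D+I)^{-1}\|\le1$, whatever the condition number of $G'$. Hence $(D-I)\Pi\psi=O(\sqrt\tau\,\varepsilon_0)$, and so
$$\|v_k\Pi\psi-e_k\psi\|\le C\sqrt\tau\,\varepsilon_0\|\psi\|_{H^m}. \tag{19}$$
Thus the orthogonalized snapshots are asymptotically independent of the medium.

For $\phi$ supported in $\bigcup_{l\le\bar k}I_l$, put $c(\phi)=(\Pi e_l^*\phi)_l$, so that $\|c(\phi)\|\le\|\phi\|$. Suppose $\|\phi\|_{H^{1/4}}\le1$, and let $\phi_\lambda$ be the part of $\phi$ with tangential frequency at most $\lambda\ge1$. Then
$$\|\phi-\phi_\lambda\|\le C\lambda^{-1/4},\qquad \Big\|\phi-\sum_le_le_l^*\phi\Big\|\le C\tau^{1/4}.$$
By (19) and Cauchy–Schwarz,
$$\Big\|Vc(\phi_\lambda)-\sum_le_le_l^*\phi_\lambda\Big\|\le C\sqrt\tau\,\varepsilon_0\sum_l\|e_l^*\phi_\lambda\|_{H^m}\le C\varepsilon_0\lambda^m .$$
Take $\lambda=\varepsilon_0^{-1/(m+1)}$ and set $\varepsilon=\varepsilon_0^{1/(4m+4)}$. Then $\|Vc(\phi)-\phi\|\le C\varepsilon$. The same argument applies to the background isometry $V^0$.

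Apply this to $w_k$ in (15), and apply (19) to the leading term of (15). With $c=c(u_k\psi)$ we obtain
$$Vc=u_k\psi+O(\varepsilon),\qquad V^0c=u_k\psi+O(\varepsilon).$$
The first relation and (18) give $V^*\hat u_k\Pi\psi=c+O(\varepsilon)$. Hence
$$V^0V^*\hat u_k\Pi\psi=u_k\psi+O(\varepsilon).$$
Since $V^*\hat U=L^*$, the first component of the left side is $\mathbf u_k\Pi\psi$. Together with (18), this proves (a).

### 4.4 Proof of (b)

Let $u(t)$ and $u^0(t)$ be the true and background waves with initial value $g_1$. Let $\Theta$ be the ramp rising linearly from $0$ to $1$ on $[-\tau/2,\tau/2]$, and put $\beta=-\frac12\int_0^xq\,dx'$. By (17),
$$(\partial_t^2+A)(u-u^0)=-qu^0=-q\,\Theta'(t-x)+O_{L^2}(1).$$
Direct differentiation gives the same final expression for $(\partial_t^2+A)(\Theta(t-x)\beta)$.

So $z=u-u^0-\Theta(t-x)\beta$ has zero Cauchy data and a source bounded in $L^2$, and it is therefore bounded in $H^1$. It vanishes for $x>t+\tau/2$. Hence $\|z(t,x,\cdot)\|_{L^2(\Gamma)}\le C\sqrt\varepsilon$ for $t-\varepsilon\le x\le t$. Average over this interval and use (a).

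### 4.5 Proof of (c)

Work near one face of the slab and extend evenly in $x$. Put
$$\ell=\lceil C_1\log^2\tau\rceil,\qquad a=\ell^{-j},\qquad q=a(1+\cos\ell y_1),\qquad t=t_{\bar k}.$$
The pulse has Fourier transform $\hat b(\xi)=4\sin(\tau\xi/2)/(\tau\xi)$. Write $\omega=\sqrt{\xi^2+\ell^2}$.

The source $qu^0$ is $O(a)$ in $H^{-3/4}$. Applying Duhamel's formula twice shows that $u-u^0$ equals the first Born term up to $O(a^2)$ in $L^2$. The $\cos\ell y_1$ coefficient of that term has Fourier transform
$$a\ell^{-2}\,\hat b(\xi)(\cos t\omega-\cos t\xi).$$
For any combination of background snapshots, the corresponding transform is $\hat b(\xi)p(\omega)$, where $p(\omega)=\sum_{k\le\bar k}c_k\cos t_k\omega$. So it suffices to show that every such $p$ satisfies
$$\|\hat b(\xi)\,(p(\omega)-\cos t\xi)\|_{L^2(\mathbb R)}>1. \tag{20}$$
Indeed, the distance in (c) is then at least $ca\ell^{-2}-Ca^2\ge c'\ell^{-j-2}$.

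Suppose (20) fails. Then $\|\hat b\,p(\omega)\|\le C\tau^{-1/2}$. The function $p$ has period $2\pi/\tau$ and exponential type at most $T$. By Bernstein's inequality, $|p|\ge\frac12\|p\|_\infty$ on an interval of length $1/T$ centred in $[2\pi/\tau,4\pi/\tau]$. On the corresponding $\xi$-interval, $\int\hat b^2\ge c\tau^2$. Hence $\|p\|_\infty\le C\tau^{-3/2}$.

For complex $|\xi|\le\sqrt\ell$ we have $|\omega-\ell|\le1$. Since $|p(\omega)|\le\|p\|_\infty e^{T|\operatorname{Im}\omega|}$, it follows that $|p(\omega)|\le C\tau^{-3/2}$ on this disc.

Let $R=\sqrt\ell/2$ and $\chi(\xi)=e^{it\xi-\xi^2/R}$. Deform $[-R,R]$ to the other three sides of the rectangle above it of height $\frac12\min(t,1)R$. If $C_1$ is large, this gives
$$\Big|\int_{-R}^Rp(\omega)\chi\,d\xi\Big|\le CR\,\tau^{-3/2}e^{-cR}\le1.$$
However, $\int_{-R}^R\chi\cos t\xi\,d\xi=\frac12\sqrt{\pi R}+o(1)$. Since $\hat b\ge1$ on $[-R,R]$, the failure of (20) bounds the difference of these two integrals by $\|\chi\|\le CR^{1/4}$. This is impossible for large $R$. ∎

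## 5. Proof of Theorem C

We may assume that $\delta$ is small. Constants depend only on $n$ and $\Lambda$. Write $d$ for the intrinsic distance of $M$, so that $d_X\le d\le Cd_X$ on $M$.

Slicing by domains of influence is standard in the boundary control method [2, 10]. We compute their volumes by testing against the constant function, as in [19], and we use one control in both media, as in [15].

### 5.1 Reduction to case (i)

Reflection across $\Gamma$ gives a Nash inequality that is uniform in the class. Hence the Neumann heat kernel satisfies $\mathsf k(s,x,y)\le Cs^{-n/2}$ for $s\le1$. Taking traces gives $1+\lambda_j\ge cj^{2/n}$.

The trace map $H^{3/4}\to L^2(\Gamma)$ is bounded. So the terms $j>j_0$ of $\mathcal F(t)$ together have norm at most $Cj_0^{-1/(2n)}$, and $\|\varphi_j\|^2_{L^2(\Gamma)}\le C(1+\lambda_j)^{3/4}$.

The function $(1-\cos t\omega)/\omega^2$ and its $\omega$-derivative are $O((1+\omega^2)^{-1})$. Under (ii), each term with $j\le j_0=\lfloor\delta^{-1/2}\rfloor$ therefore changes by at most $C\delta$. Thus (ii) implies (i) with $C\delta^{1/(4n)}$ in place of $\delta$. From now on we assume (i).

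### 5.2 Functions that separate points

Let $\mathcal Z=\Gamma\cup\{*\}$ and $\sigma_*=0$. For $z\in\Gamma$, put $\sigma_z(y)=-\gamma\,\vartheta(d_\Gamma(y,z))$. Here $\vartheta$ is a fixed smooth nondecreasing function, equal to $s^2$ near $0$ and constant beyond a small uniform radius.

Choose $\gamma>0$ so small that $|\sigma_z|\le1/(8\Lambda)$, $|\nabla^2\sigma_z|\le1$, and $\sigma_z$ is $\frac14$-Lipschitz for $d_X$. These boundary functions are the same for $M_1$ and $M_2$. On either manifold define the $1$-Lipschitz functions
$$\varrho_z(x)=\max_{y\in\Gamma}\,(\sigma_z(y)-d(x,y)),\qquad z\in\mathcal Z.$$
Then $\varrho_z|_\Gamma=\sigma_z$ and $\varrho_*=-d(\cdot,\Gamma)$.

Given $z$ and $y$, let $\xi$ be the outward unit vector at $y$ with tangential part $\nabla\sigma_z(y)$. Put $\zeta(z,y)=\exp_y(2\rho\xi)$.

**Lemma 6.** *For a small uniform $\rho$, the ball $B(\zeta,\rho)$ is disjoint from $M$, and for all $x\in M$,*
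$$\sigma_z(y)-d(x,y)\le\sigma_z(y)+2\rho-d_X(x,\zeta)\le\varrho_z(x). \tag{21}$$

*Proof.* For small $\rho$, the point $\zeta$ lies at least $1.9\rho$ outside $M$. The first inequality in (21) is the triangle inequality.

We claim that $y'\mapsto\sigma_z(y')+d_X(y',\zeta)$ attains its minimum over $\Gamma$ at $y$. If $d_X(y,y')\ge6\rho$, its value is at least $\sigma_z(y)+2.5\rho$, by the Lipschitz bound. The remaining points lie in the ball of radius $7\rho$ about $y$ in $\Gamma$. There, geodesics from $\zeta$ meet $\Gamma$ at angles bounded below, so the Hessian of the function is at least $c/\rho-C>0$. Its gradient vanishes at $y$, which proves the claim.

Let $y'$ be the first point of $\Gamma$ on a minimizing geodesic from $x$ to $\zeta$. Then $d_X(x,\zeta)=d(x,y')+d_X(y',\zeta)$, and the claim gives the second inequality. ∎

**Lemma 7.** *Let $x,x'$ lie in the same manifold, and let $\eta$ be small. Suppose that $\varrho_z(x')\le\varrho_z(x)+\eta$ for all $z\in\mathcal Z$, and that $\varrho_*(x')\ge\varrho_*(x)-\eta$. Then $d(x,x')\le C\sqrt\eta$.*

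*Proof.* Let $z$ be a nearest boundary point to $x'$, so that $\varrho_z(x')=\varrho_*(x')$. Let $y$ attain the maximum defining $\varrho_z(x)$. Then
$$\sigma_z(y)-d(x,y)\ge-d(x,\Gamma)-2\eta.$$
It follows that $d_\Gamma(y,z)+|\nabla\sigma_z(y)|\le C\sqrt\eta$ and $|d(x,y)-d(x',z)|\le3\eta$.

For this $y$, both inequalities in (21) are equalities. So the path from $x$ through $y$ to $\zeta$ is minimizing in $X$, and $x=\exp_y(-d(x,y)\xi)$. The point $x'$ lies on the inward normal geodesic from $z$. The initial vectors of these two geodesics are $C\sqrt\eta$ apart. The conclusion follows because the geodesic flow is uniformly Lipschitz for bounded times. ∎

### 5.3 One control serves both manifolds

For numbers $c_z\le R+1/(4\Lambda)$, define
$$M_i(c)=\{x\in M_i:\ \varrho_z(x)+c_z>0\text{ for some }z\in\mathcal Z\}.$$
Use the centres $\zeta(z,y)$ with times $\sigma_z(y)+c_z+\rho$, keeping the pairs for which $\sigma_z(y)+c_z>0$. Theorem A applies to this family with a larger uniform $\Lambda$. By (21), its function $r$ satisfies
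$$M_i\cap\{r>0\}=M_i(c),\qquad r|_\Gamma\le\sup_z(\sigma_z+c_z).$$

Apply Proposition 3 in $M_1$ to $\phi=\min\{1,(r/h-1)_+\}$, and apply Lemma 2 to $v=1$. Take $h=(C'/|\log\delta|)^{1/N_2}$ with $C'$ large. We obtain $f$ with
$$\|W_1f-1_{M_1(c)}\|^2\le Ch,\qquad \delta\|f\|^2_{C^1L^2}\le h.$$
By finite propagation speed, $W_if$ is supported in $M_i(c)$ for both values of $i$. Also $\langle W_if,1\rangle=\iint f$ for both, because $q=0$.

The product formulas for sine and cosine give
$$\langle Wf,\cos(t\sqrt A)W\tilde f\rangle=\frac14\sum_\pm\iint\big\langle f'(a),[\mathcal F(a+b\pm t)-\mathcal F(a-b\pm t)]\tilde f'(b)\big\rangle\,da\,db. \tag{22}$$
For such controls and $|t|\le1/(2\Lambda)$, assumption (i) shows that the values of (22) in $M_1$ and $M_2$ differ by $O(h)$. Hence the two quantities
$$\|W_if-1_{M_i(c)}\|^2-\operatorname{vol}M_i(c)=\|W_if\|^2-2\iint f,\qquad i=1,2,$$
differ by $O(h)$. This gives $\operatorname{vol}M_1(c)\le\operatorname{vol}M_2(c)+Ch$, and the reverse inequality follows by symmetry. Using the same identity once more,
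$$|\operatorname{vol}M_1(c)-\operatorname{vol}M_2(c)|\le Ch,\qquad \|W_if-1_{M_i(c)}\|\le C\sqrt h\quad(i=1,2). \tag{23}$$

### 5.4 Matching small cells

Put $\eta=h^{1/(4n+2)}$. A point $x$ of either manifold defines a *cell pair*
$$S_i=\{x'\in M_i:\ \varrho_z(x')\le\varrho_z(x)+\eta\ \text{ for all }z,\ \ \varrho_*(x')>\varrho_*(x)-\eta\},\qquad i=1,2.$$
We have $S_i=M_i(c')\setminus M_i(c)$, where $c_z=-\varrho_z(x)-\eta$ and $c'$ is obtained by increasing $c_*$ by $2\eta$. By (23), one control approximates both $1_{S_1}$ and $1_{S_2}$ within $C\eta^{2n+1}$. One of the two cells contains $B(x,\eta)$, so both have volume at least $c\eta^n$, and their volumes have ratio $1+O(\eta)$.

Both cells have diameter at most $C\eta^{1/4}$. To see this, say $x\in M_1$. For $S_1$ the bound follows from Lemma 7. Given $x'\in S_2$, choose a point $x''$ in the $M_1$-cell of the pair defined by $x'$. Lemma 7, with $2\eta$, gives $d(x,x'')\le C\sqrt\eta$. Hence, for all $z$,
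$$\varrho_z(x)+\eta\ge\varrho_z(x')\ge\varrho_z(x'')-\eta\ge\varrho_z(x)-C\sqrt\eta .$$
Every $\varrho_z$ therefore oscillates by at most $C\sqrt\eta$ on $S_2$, and Lemma 7 applies again.

Write $x_1\sim x_2$ if $x_1\in S_1$ and $x_2\in S_2$ for some cell pair. Every point of either manifold has a partner. The distances of two partners to the boundary differ by at most $2\eta$.

### 5.5 Recovering distances

Put $s=\eta^{1/6}$. If $d(x,\Gamma)\ge s^{1/4}$, then, uniformly in $y\in M$,
$$(4\pi s)^{n/2}\,\mathsf k(s,x,y)=e^{-d(x,y)^2/4s}+O(s). \tag{24}$$
Indeed, cut off the Gaussian $(4\pi s')^{-n/2}e^{-d(x,\cdot)^2/4s'}$ at radius $s^{1/4}$, for $0<s'\le s$. Since $|\Delta d^2-2n|\le Cd^2$ there, its residual in the heat equation is $O(1)$ in $L^1$ and $O(s'^{-n/2})$ in $L^\infty$. Duhamel's formula, split at $s/2$, and the bound $\mathsf k\le Cs^{-n/2}$ give (24).

Next use
$$e^{-sA}=(4\pi s)^{-1/2}\int e^{-t^2/4s}\cos(t\sqrt A)\,dt.$$
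The part with $|t|>1/(2\Lambda)$ has norm $O(e^{-c/s})$. So (22) shows that, for any two cell pairs,
$$\big|\langle1_{S_1},e^{-sA_1}1_{S_1'}\rangle-\langle1_{S_2},e^{-sA_2}1_{S_2'}\rangle\big|\le C\eta^{2n+1}.$$
Divide by the volumes and insert (24). The Gaussian varies by at most $C\eta^{1/4}s^{-1/2}=Cs$ over a product of cells. Consequently, if $x_1\sim x_2$, $y_1\sim y_2$, and one of the $x_i$ has depth at least $2s^{1/4}$, then
$$\big|e^{-d(x_1,y_1)^2/4s}-e^{-d(x_2,y_2)^2/4s}\big|\le Cs .$$
In particular, if either of these two distances is at most $\sqrt s$, they differ by at most $Cs$.

Now take $x_1\sim x_2$ and $y_1\sim y_2$, all of depth at least $2s^{1/4}$. Normal retraction of $M_1$ onto the set of points of depth at least $2s^{1/4}$ is $(1+Cs^{1/4})$-Lipschitz. So within that set there is a path from $x_1$ to $y_1$ of length at most $d(x_1,y_1)+Cs^{1/4}$.

Divide the path into $O(s^{-1/2})$ pieces of length at most $\sqrt s$, and choose a partner for each interior vertex. Summing gives
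$$d(x_2,y_2)\le d(x_1,y_1)+Cs^{1/4}.$$
The reverse inequality follows by symmetry.

Thus $\sim$, restricted to these points, is a correspondence of distortion $Cs^{1/4}$ between $3s^{1/4}$-dense subsets of $M_1$ and $M_2$. Hence
$$d_{GH}(M_1,M_2)\le Cs^{1/4}\le C|\log\delta|^{-1/(24(4n+2)N_2)} .\qquad∎$$
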